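\documentclass[reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{\sc Theorem}[section]
\newtheorem{lemma}[theorem]{\sc Lemma}
\newtheorem{remark}{\sc Remark}
\def\os{\Omega_0^s}
\def\R{\mathbb R}
\def\e{\varepsilon}
\def\p{\partial}
\def\A{\mathcal A}
\def\M{\mathcal M}
\def\L{\mathcal L}
\def\B{\mathfrak B}
\def\cc{\mathfrak c}
\def\jj{\mathsf j}
\def\tr{\mathsf t}
\def\dv{\mathsf d}
\def\Id{\operatorname{Id}}
\def\step#1{\smallskip\noindent{Step #1.}\ }

\title[Breakdown of small motions of a solid in a viscous fluid]
{On the breakdown of small solutions for quasilinear elastodynamics coupled to the Navier-Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The motion of a quasilinear elastic solid in an incompressible viscous fluid is well-posed locally in time. We prove that smallness of the data does not give global existence. For the St.\ Venant-Kirchhoff law, and for every isotropic law satisfying two explicit nondegeneracy conditions, there are infinitely many spherical shells for which data arbitrarily close to rest in $C^\infty$ lead to a gradient catastrophe in finite time, whatever the viscosity. For a generic stored energy, the same holds for any prescribed spherical shell. The breakdown is caused by a resonance between a free oscillation of the solid and its own characteristics.
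\end{abstract}

\maketitle

\section{Introduction}
We show that the equations for a nonlinear elastic solid immersed in a Navier-Stokes fluid have solutions which start arbitrarily close to rest, in every $C^N$ norm, and lose regularity in finite time. No force is applied, the strain and the velocity remain small, and no contact occurs.

Coutand and Shkoller proved local well-posedness for a linear solid in \cite{CS1} and for a St.\ Venant-Kirchhoff solid in \cite{CS2}; see \cite{RV,BGT} for later improvements in the linear case. The next question is whether the viscosity of the fluid keeps small solutions smooth for all time. It does when damping is added to the solid \cite{IKLT,KO,IKO,IK}. Without damping, Coutand \cite{Cou} obtained global solutions near flat equilibria for the linear wave equation, and Disser and Luckas \cite{DL} treated a linear solid with a fixed interface. For a bounded undamped body with a moving interface the problem is listed as open in \cite{Dis}, even for a linear law.

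Avalos and Triggiani \cite{AT} observed that some bodies carry {\it pressure waves}, which leave the fluid at rest and are therefore not damped; see also \cite{DL,Dis}. For a linear law these oscillations are harmless. In a flat periodic layer with a nonlinear law they are plane waves, which break by the classical results of Lax \cite{Lax} and Klainerman and Majda \cite{KM}. In a bounded body this argument fails, because curvature makes the waves dispersive. A wave of frequency $n$ disperses at the rate $1/n$, while it steepens at the rate $O(n^{-N})$ if the data are small in $C^{N+2}$. In similar one-dimensional problems, dispersion gives almost global existence \cite{Del} and even time-periodic solutions \cite{TY}. Energy must therefore travel a long way in frequency before a singularity can form.

We obtain this transfer from a resonance. An oscillation of amplitude $\e$ modulates the speed of sound. In suitable shells, the modulation makes the characteristics converge to a periodic orbit at a rate proportional to $\e^3$. A very weak pulse placed on that orbit is compressed exponentially, until it is too steep for dispersion to save it. There are two main difficulties. The oscillation has to survive for a time $\e^{-3}|\log\e|$, whereas the usual energy estimate grows at the rate $\e$. We deal with this by an almost conserved {\it wave action}, at the level of $H^{1/2}$. We must also prove that a third-order resonance coefficient is not zero. We compute it in the limit of a small cavity.

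Several ideas have antecedents. For linear waves between periodically moving walls, growth caused by an attracting periodic characteristic is well known \cite{Coo,LP,DD}. Maspero and Murgante \cite{MM} used a transport term generated by the solution itself to obtain finite growth of Sobolev norms for a fractional quasilinear Schr\"odinger equation. Our Riccati equation is of the type found by Lax and John \cite{Lax,John}, and our uniqueness proof uses the relative energy of Dafermos \cite{Daf}.

We now formulate the problem. Let $\Omega\subset\R^3$ be a smooth bounded container which contains the ball $\{|X|\le b\}$, and let the solid have the reference configuration $\os=\{a<|X|<b\}$. Its deformation is $\eta(t,\cdot)$, and the fluid fills $\Omega^f(t)=\Omega\setminus\eta(t,\overline{\os})$. With $\nu>0$ and $\mathsf T=\nu(\nabla u+\nabla u^T)-q\Id$, the equations are
\begin{subequations}\label{fsi}
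\begin{alignat}{2}
\eta_{tt}&=\operatorname{div}DW(\nabla\eta)+f&\quad&\text{in }\os,\\
u_t+u\cdot\nabla u&=\operatorname{div}\mathsf T,\quad \operatorname{div}u=0&&\text{in }\Omega^f(t),\\
u\circ\eta=\eta_t,\quad DW(\nabla\eta)\mathbf n&=(\mathsf T\circ\eta)\operatorname{Cof}(\nabla\eta)\mathbf n&&\text{on }\p\os,\\
u&=0&&\text{on }\p\Omega,
\end{alignat}
\end{subequations}
where $\mathbf n$ is the outward normal to $\os$. The stored energy $W$ is smooth near $\Id$, frame-indifferent and isotropic, with $DW(\Id)=0$ and with Lam\'e constants $\mu>0$, $3\lambda+2\mu>0$. The St.\ Venant-Kirchhoff law is $W=\frac\lambda2(\operatorname{tr}E)^2+\mu\operatorname{tr}E^2$, where $2E=\nabla\eta^T\nabla\eta-\Id$.

The proof is organized as follows. Section \ref{s2} reduces (\ref{fsi}) to a wave equation on an interval, and the theorems are stated in Section \ref{s4}. In Sections \ref{s5}--\ref{s8} we prove a breakdown theorem for such equations under a resonance hypothesis. Section \ref{s9} verifies the hypothesis for explicit shells. Uniqueness, which shows that no non-radial solution avoids the singularity, is proved in Section \ref{s10}. Section \ref{s11} treats arbitrary shells.

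\section{Radial formulation of the problem}\label{s2}
Let $x=|X|\in I=[a,b]$, $\ell=b-a$, and $\Phi(p,\beta)=W(\operatorname{diag}(1+p,1+\beta,1+\beta))$. For $\eta=(1+r(t,x)/x)X$ and $f=0$, the equation in the solid is
\begin{equation}\label{rad}
r_{tt}=x^{-2}\p_x(x^2\Phi_p)-x^{-1}\Phi_\beta,\qquad (p,\beta)=(r_x,r/x).
\end{equation}
Suppose that $r(t,a)$ and $r(t,b)$ do not depend on $t$. Take $u=0$, and in each component of the fluid let $q$ be the value of $-\Phi_p/(1+\beta)^2$ on the adjacent face of the shell. This solves (\ref{fsi}) for every $\nu$ and $\Omega$. We call such a solution a {\it pressure wave}, and we use the same name when a radial force acts on the solid.

Equation (\ref{rad}) is invariant under the simultaneous dilation of $t,x,r$, so only the ratio $a/b$ matters. We may also choose the unit of time so that $\lambda+2\mu=1$. The quadratic part of $x^2\Phi$ is then $\frac12x^2(r_x+2r/x)^2$, up to an exact derivative.

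By the implicit function theorem, small boundary values determine a small static solution $\bar r$. The function $\psi=x(r-\bar r)$ satisfies
\begin{equation}\label{eq}
\psi_{tt}=\p_x\big[F_p(x,\psi,\psi_x)\big]-F_\psi(x,\psi,\psi_x)\ \text{ in } I,\qquad \psi=0\ \text{ on }\p I .
\end{equation}
Here $F(x,\psi,p)$ is $x^2\Phi(\bar r'+p/x-\psi/x^2,\ \bar r/x+\psi/x^2)$ minus its affine part in $(\psi,p)$. Note that $F_{pp}=\Phi_{pp}$ and $F_{ppp}=\Phi_{ppp}/x$. When $\bar r=0$, the linearized equation is $\psi_{tt}=\psi_{xx}-2x^{-2}\psi$.

\section{Notation and conventions}\label{s3}
In Sections \ref{s5}--\ref{s8}, $F(x,\psi,p;\sigma)$ is any smooth function which depends on a small parameter $\sigma$, vanishes to second order at $\psi=p=0$, and satisfies $c^2:=F_{pp}>0$ and $F_{ppp}\ne0$. Changing $\psi$ to $-\psi$ if necessary, we take $F_{ppp}>0$. We write
$$p=\psi_x,\qquad v=\psi_t,\qquad U=(\psi,p,v),\qquad D_\pm=\p_t\pm c\,\p_x .$$
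A {\it ray} is an integral curve of $D_+$ or $D_-$ which switches to the other family whenever it reaches $\p I$.

The linearization of (\ref{eq}) at $0$ is $\psi_{tt}+A_\sigma\psi=0$, and we assume that $A_0>0$. Let $\omega_n(\sigma)^2$, $n\ge1$, be the Dirichlet eigenvalues and $\varphi_n$ the real normalized eigenfunctions. Let $L(\sigma)=\int_I dx/c(x,0,0;\sigma)$ be the travel time. Recall that $\omega_n=n\pi/L+O(1/n)$ and $\p_x^j\varphi_n=O(n^j)$. The norm $\|\cdot\|$ is that of $L^2(I)$, or of $\ell^2$ for sequences.

We use the following classical facts on one-dimensional hyperbolic boundary value problems \cite{LY}.
\begin{itemize}
\item[(L1)] Smooth data with $U$ small, compatible to all orders, give a unique smooth solution of (\ref{eq}). It continues as long as $U$ stays small and its first derivatives stay bounded. Data of size $\e$ in $C^{j+2}$ give a solution of size $O(\e)$ in $C^j$ for $|t|\le1$.
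\item[(L2)] Let a smooth function on $[t_0,t_1]\times I$, with $U$ small, vanish on $\p I$ and solve (\ref{eq}) up to a residual $h$ which is small in $C^{j+2}$. Multiply $h$ by a fixed cutoff in time, equal to $1$ near $t_0$. The resulting problem, with the same data at $t_0$, has a smooth solution within $C\|h\|_{C^{j+2}}$ of the given function in $C^j$.
\end{itemize}

The constants $C$, and those in $O(\cdot)$ and $\lesssim$, never depend on $\e$. In Sections \ref{s7} and \ref{s8}, constants with a numerical subscript are in addition independent of the orders $N$ and $K$ introduced below, once $\e$ is small enough.

\section{The main theorems}\label{s4}
A pressure wave {\it breaks} at $T_*<\infty$ if it is smooth for $0\le t<T_*$ and
$$\limsup_{t\to T_*}\big(\|\nabla^2\eta(t)\|_{L^\infty}+\|\nabla\eta_t(t)\|_{L^\infty}\big)=\infty .$$
We measure its size by
$$[\eta]_N=\|\eta(0)-\Id\|_{C^N}+\|\eta_t(0)\|_{C^N}+\sup_{t<T_*}\big(\|\eta(t)-\Id\|_{C^1}+\|\eta_t(t)\|_{C^0}\big).$$
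We consider the conditions
\begin{equation}\label{nd}
\text{(a)}\quad \Phi_{ppp}(0)\neq0,\qquad\qquad \text{(b)}\quad 2\Phi_{ppp}(0)\ne\Phi_{pp\beta}(0).
\end{equation}
The first is genuine nonlinearity of longitudinal waves. The second says that their speed responds to a volume-preserving axial stretch. For the St.\ Venant-Kirchhoff law, $\Phi_{ppp}(0)=3(\lambda+2\mu)$ and $\Phi_{pp\beta}(0)=2\lambda$, so both hold for all admissible Lam\'e constants.

For $m\ge1$, define $0<a_m<b_m$ by
\begin{equation}\label{shell}
b_m-a_m=\pi(m+\tfrac13),\qquad \sqrt3\,(1+a_mb_m)=b_m-a_m .
\end{equation}
Then $a_m\to1/\sqrt3$ and $b_m\to\infty$.

\begin{theorem}\label{main}
Assume {\rm(\ref{nd}a)} and {\rm(\ref{nd}b)}. There is an $m_0$ with the following property. Let $a/b=a_m/b_m$ with $m\ge m_0$, let $f=0$, and let $\nu$, $\Omega$ and $N$ be arbitrary. Then for all small $\e>0$, the system (\ref{fsi}) has a pressure wave with $[\eta]_N\le C\e$ which breaks at a time $T_*\le C\e^{-3}|\log\e|$.
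\end{theorem}

In this theorem the outer radius is displaced by $O(\e^2)$. The data of \cite{CS2} are instead an initial velocity and a force, with $\eta(0)=\Id$. The next result is set in that class.

\begin{theorem}\label{rest}
Assume {\rm(\ref{nd}a)}. Let $m$ be large, $b=b_m$, and $N$ arbitrary. For all small $\e>0$ there are $a=a_m+O(\e^2)$ and a smooth force $f$, supported in $0<t<1$, with $\|f\|_{C^N}\le C\e$, such that the solution starting from rest with $\eta(0)=\Id$ is a pressure wave which breaks, and $[\eta]_N\le C\e$.
\end{theorem}

Let $\mathcal W$ be the set of admissible stored energies, viewed as symmetric functions of the principal stretches in $C^\infty([\frac12,\frac32]^3)$. Every such function defines a smooth $W$ by \cite{Ball}, and $\mathcal W$ is a Baire space.

\begin{theorem}\label{generic}
Let $0<a<b$ be arbitrary and $f=0$. For $W$ in a residual subset of $\mathcal W$, and for every $N$, there are breaking pressure waves with $[\eta]_N$ arbitrarily small.
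\end{theorem}

A {\it classical solution} of (\ref{fsi}) is one for which $\eta(t,\cdot)$ is an embedding into $\Omega$, and $\eta\in C^2$, $u\in C^1$, $q\in C^0$ up to the boundary in space and time. The solutions of \cite{CS2} are classical, by Sobolev embedding.

\begin{theorem}\label{unique}
There is a $\delta_*>0$, depending only on $W,a,b$ and locally uniform in them, such that a pressure wave with $[\eta]_0\le\delta_*$ is the only classical solution with its data. In particular, if the wave breaks at $T_*$, no classical solution with these data exists on $[0,T_*]$.
\end{theorem}

\begin{remark}
Our shells have fluid in their cavity, as \cite{CS2} allows. All our waves satisfy $\eta=\Id$ on $|X|=a$. The theorems therefore also hold for a solid attached to a rigid core and surrounded by a connected fluid, which is one of the two geometries of \cite{IK}. We do not treat the full ball, where the waves focus at the center.
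\end{remark}

\section{Preliminary results}\label{s5}
\begin{lemma}\label{ric}
Let $\kappa=\frac12c_pc^{-3/2}>0$. There are smooth functions $J_\pm,B_\pm,E_\pm$ of $(x,U;\sigma)$ such that, for every solution of (\ref{eq}) with $U$ small, the quantities $Z_\pm=c^{1/2}v_x\mp c^{-1/2}v_t-J_\pm$ coincide on $\p I$ and satisfy
\begin{align}
D_\pm Z_\pm&=\kappa Z_\pm^2+B_\pm Z_\pm+E_\pm,\label{R1}\\
2\kappa Z_\pm+B_\pm&=2\p_t\log c-D_\pm\log c .\label{R2}
\end{align}
\end{lemma}

\begin{proof}
Write (\ref{eq}) as $v_t=c^2p_x+G(x,\psi,p)$ and set $y_\pm=D_\mp v$. Then
$$D_\pm v=y_\mp,\qquad D_\pm p=\pm(y_\mp-G)/c,\qquad D_\pm\psi=v\pm cp .$$
Thus $D_\pm$ of a function of $(x,U)$ is affine in $y_\mp$ and does not involve $y_\pm$. Differentiating (\ref{eq}) in time gives $v_{tt}=\p_x(c^2v_x)+\Theta v$. The coefficient $\Theta=\p_x[F_{p\psi}]-F_{\psi\psi}$ is affine in $y_\pm$, with $\p\Theta/\p y_\pm=c_\psi/c$. For $z_\pm=\mp c^{-1/2}y_\pm$ we obtain
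$$D_\pm z_\pm=\mp c^{-1/2}\Big[\frac{D_\mp c}{2c}(y_\pm-y_\mp)-\frac{D_\pm c}{2c}y_\pm+\Theta v\Big].$$
The products $y_+y_-$ cancel. The right side is the sum of $\kappa z_\pm^2$, of an affine function of $z_\pm$, and of a term $j_\pm(x,U)y_\mp$. We remove the last term by subtracting the solution of
$$\p_vJ_\pm\pm c^{-1}\p_pJ_\pm=j_\pm,\qquad J_\pm|_{v=0}=0 .$$
This gives (\ref{R1}). The derivative of the right side with respect to $z_\pm$ is $(D_\mp c-D_\pm c)/2c+(c_pv_x+c_\psi v)/c$, which gives (\ref{R2}). Finally, $v=v_t=0$ on $\p I$.
\end{proof}

\begin{lemma}\label{crit}
There are $\delta_0,Z_0>0$, locally uniform in $F$, with the following property. If $\sup|U(t_0)|<\delta_0$ and $\max Z_\pm(t_0)>Z_0$, then the maximal time of existence satisfies $T_*\le t_0+1$. Moreover $|U|\le C\sup|U(t_0)|$ on $[t_0,T_*)$, and the first derivatives of $U$ are unbounded there.
\end{lemma}

\begin{proof}
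The functions $v\mp\int_0^pc\,dp$ are opposite on $\p I$, and their $D_\pm$ derivatives are $O(|U|)$. Gronwall's inequality bounds $U$ for a unit time. If $Z_0$ is large, (\ref{R1}) forces $Z$ to become infinite along a ray within that time. We conclude by (L1).
\end{proof}

For a function $w$ vanishing on $\p I$, we define at each time
$$\A=\|A_0^{1/4}w\|+\|A_0^{-1/4}w_t\|,\qquad M=\|w\|_{C^2(I)}+\|w_t\|_{C^1(I)} .$$
The quantity $\A^2$ is the wave action.

\begin{lemma}\label{interp}
We have $\|(w,w_x,w_t)\|_{L^\infty}\lesssim(M\A)^{1/2}$ and $\|w\|_{H^1}^2\lesssim(M\A^2)^{2/3}$. If $\mathcal N(x,\mathbf w)$ is smooth and vanishes to second order at $\mathbf w=0$, and if $\mathbf w=(w,w_x)$ is small, then
\begin{equation}\label{bil}
\|A_0^{-1/4}\mathcal N(x,\mathbf w)\|+\|A_0^{-1/4}\p_x[\mathcal N(x,\mathbf w)]\|\lesssim M\A .
\end{equation}
\end{lemma}

\begin{proof}
By interpolation, $\|w\|_{H^{1/2}}\lesssim\A$ and $A_0^{-1/4}\p_x$ maps $H^{1/2}$ to $L^2$. For $y$ in an interval adjacent to $x$, of length comparable to $|w_x(x)|/M$, we have $|w(x)-w(y)|\ge\frac12|w_x(x)||x-y|$. Inserting this in the Gagliardo seminorm of $w$ gives
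$$\int_I|\mathbf w|^3\lesssim M\A^2 .$$
This implies the $H^1$ bound. It also implies $\|\mathbf w\|_{L^\infty}^4\lesssim M^2\A^2$, since $\mathbf w$ has Lipschitz constant $O(M)$. Next, test $w_t$ against a tent function of height one and width comparable to $\|w_t\|_{L^\infty}/M$. Such tents are bounded in $D(A_0^{1/4})$, so $\|w_t\|^2_{L^\infty}\lesssim M\A$.

If $|\mathbf w(y)|\le|\mathbf w(x)|$, the values of $\mathcal N$ at $x$ and $y$ differ by at most a constant times $\min(M|\mathbf w(x)||x-y|,\ |\mathbf w(x)|^2)$. By the symmetry of the Gagliardo integral,
$$\|\mathcal N\|_{H^{1/2}}^2\lesssim M\int_I|\mathbf w|^3\lesssim M^2\A^2 .\qedhere$$
\end{proof}

\section{The approximate periodic wave and its rays}\label{s6}
Fix a mode $m$, rescale time so that $\omega_m(0)=1$, and put $\rho(\sigma)=\omega_m(\sigma)L(\sigma)/\pi$. We assume the following.
\begin{itemize}
\item[(H1)] The number $\rho(0)>1$ is rational, with reduced denominator $k\ge3$, and $\rho'(0)\ne0$.
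\item[(H2)] At $\sigma=0$, no $\omega_n$ is an integer $l\ge2$, and $\omega_n+\omega_j\notin\{1,\dots,k\}$ whenever $n\neq m$ and $j\ne m$.
\end{itemize}
Let $\zeta=\e e^{i\theta}$. A smooth function of $(\e,\theta)$ is {\it graded} if its Taylor series in $\e$ is a power series in $\zeta$ and $\bar\zeta$. The coefficient of $\e^j$ then contains only harmonics $e^{il\theta}$ with $|l|\le j$ and $l\equiv j\pmod 2$. The {\it top part} of the series is obtained by setting $\bar\zeta=0$.

\subsection{The periodic wave}
Given $K>k$, Lindstedt's method provides
$$\psi^a=(\zeta+\bar\zeta)\varphi_m+\sum_{j=2}^K\e^j\psi_j(\theta,x;\sigma),\qquad\theta=\omega t,\qquad\omega=\omega_m(\sigma)+O(\e^2).$$
It is a polynomial in $\zeta,\bar\zeta$, even in $\theta$, which vanishes on $\p I$ and solves (\ref{eq}) up to $O(\e^{K+1})$ in every $C^j$. Indeed, at each order we have to invert $A_\sigma-l^2\omega_m^2$ on the $l$-th cosine. For $l\ne1$ this is possible by (H2) when $\sigma$ is small. The case $l=1$ occurs at odd orders only, and its one solvability condition determines the next coefficient of $\omega$, which is a polynomial in $\e^2$. A superscript $a$ will denote a quantity evaluated on $\psi^a$.

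\subsection{The return map}
We unfold a round trip by means of $s\in[0,2\ell]$, with $x=a+s$ for $s\le\ell$ and $x=2b-a-s$ for $s\ge\ell$. The rays of $\psi^a$ solve $d\theta/ds=\omega/c^a$. Let $\Pi$ send the value of $\theta$ at $s=0$ to its value at $s=2\ell$. Then $\Pi(\theta)-\theta$ is graded, and equals $2\pi\rho(\sigma)$ at $\e=0$.

We have $e^{2\pi il\rho(0)}\ne1$ for $0<|l|<k$. Hence successive graded changes of variable $\xi=\theta+O(\e)$ remove these harmonics up to order $\e^k$, and $\Pi$ becomes
\begin{equation}\label{nf}
\xi\mapsto\xi+2\pi\rho(0)+\Delta(\e^2,\sigma)+2\operatorname{Re}\big(\cc(\sigma)\e^ke^{ik\xi}\big)+O(\e^{k+1}),
\end{equation}
where $\Delta(0,\sigma)=2\pi(\rho(\sigma)-\rho(0))$. The top part of a product is the product of the top parts. Thus $\cc:=\cc(0)$ depends only on the top part of $\Pi$ at $\sigma=0$. That part is a formal holomorphic map $\zeta\mapsto e^{2\pi i\rho(0)}\zeta+\cdots$, and its normal form is $\zeta\mapsto e^{2\pi i\rho(0)}\zeta\exp(i\cc\zeta^k+\cdots)$. Our last hypothesis is
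\begin{itemize}
\item[(H3)] $\cc\ne0$.
\end{itemize}

\begin{theorem}\label{oned}
Assume {\rm(H1)--(H3)}, and let $N\geq3$. For all small $\e>0$ there are $\sigma=O(\e^2)$ and a smooth solution of (\ref{eq}), with data of size $O(\e)$ in $C^{N+1}$, which satisfies the hypotheses of Lemma \ref{crit} at a time $t_0\le C\e^{-k}|\log\e|$. Moreover $U=O(\e)$ on $[0,T_*)$.
\end{theorem}

The proof ends in Section \ref{s8}. By (H1) we can solve $\Delta(\e^2,\sigma)=0$ for $\sigma=O(\e^2)$, as a smooth function of $\e^2$. We make this choice from now on, and set
$$\gamma=|\cc|\e^k/L(0),\qquad\Gamma=2k\gamma .$$

\begin{lemma}\label{phase}
There are functions $\Xi_\pm(\theta,x)\in\R/\frac{2\pi}k\mathbb Z$ and $P_\pm(\theta,x)=c^a(1+O(\e))$, with bounded first derivatives, such that $\Xi_+=\Xi_-$ and $P_+=P_-$ on $\p I$, and
\begin{align*}
D^a_\pm\Xi_\pm&=-\gamma\sin k\Xi_\pm+O(\e\gamma),\\
D^a_\pm\log P_\pm+2\p_t\log c^a-D^a_\pm\log c^a&=\Gamma\cos k\Xi_\pm+O(\e\gamma).
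\end{align*}
Moreover $\Xi_+(0,x_0)=0$ at some $x_0$ whose distance to $\p I$ is bounded below.
\end{lemma}

\begin{proof}
After a translation of $\xi$, the map (\ref{nf}) is $\xi+2\pi\rho(0)+R(\xi)$, with $R=-2L(0)\gamma\sin k\xi+O(\e\gamma)$ in $C^1$. Let $\chi(s)$ be the fraction of the unperturbed round-trip time spent in $[0,s]$. If the ray through $(\theta,s)$ leaves $s=0$ with coordinate $\xi$, set $\Xi=\xi+\chi(s)R(\xi)$. The values at $s=0$ and $s=2\ell$ differ by $2\pi\rho(0)\in\frac{2\pi}k\mathbb Z$, and $\Xi_\theta=1+O(\e)$. Furthermore,
$$\omega\Xi_\theta+c^a\Xi_s=c^a\chi'R(\xi)=-\gamma\sin k\Xi+O(\e\gamma),$$
and this estimate may be differentiated in $\theta$. Doing so and eliminating $\Xi_s$, we find
$$D^a\log\Xi_\theta=\p_t\log c^a-k\gamma\cos k\Xi+O(\e\gamma).$$
We take $P=c^a/\Xi_\theta^2$. Finally, $\Xi_+(0,\cdot)$ sweeps an interval of length $\pi\rho(0)+O(\e)$, and $\pi\rho(0)>2\pi/k$.
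\end{proof}

\section{Estimate for the wave action}\label{s7}
The linearization of (\ref{eq}) at $\psi^a$ has the form $w_{tt}+A(\theta)w=0$. The operator $A(\theta)=A_0+O(\e)$ is symmetric and of second order, with graded coefficients. We consider smooth solutions of
\begin{equation}\label{lin}
w_{tt}+A(\theta)w=h,\qquad w=0\ \text{ on }\p I .
\end{equation}
Two directions need separate treatment, namely the phase and the amplitude of the periodic wave. Let $\mathbf E=(\psi^a,\omega\p_\theta\psi^a)$, which is a polynomial in $\zeta,\bar\zeta$. For a pair $(e,e')$ put $\Omega(e,e')=\int_I(we'-w_te)$. With derivatives taken at fixed $\sigma$, set
$$\alpha_1=\Omega(\e^{-1}\p_\theta\mathbf E),\qquad\alpha_2=\Omega(\p_\e\mathbf E),\qquad\alpha=\Omega(\p_\zeta\mathbf E)=\tfrac12e^{-i\theta}(\alpha_2-i\alpha_1).$$
Differentiating the equation of $\psi^a$ in $\theta$ and in $\e$ gives
\begin{equation}\label{al}
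\dot\alpha_1=-\int_I h\,\e^{-1}\psi^a_\theta+O(\e^K\A),\qquad
\dot\alpha_2=-\e\omega_\e\alpha_1-\int_I h\,\psi^a_\e+O(\e^K\A).
\end{equation}

\begin{lemma}\label{action}
There is a positive quadratic form $\tilde\A^2$ in $(w,w_t)$, depending on $\theta$, such that $C_0^{-1}\A\le\tilde\A\le C_0\A$ and
$$\frac{d}{dt}\tilde\A\le C\e^{k+1}\A+C|\alpha|+C_0\|A_0^{-1/4}h\| .$$
\end{lemma}

\begin{proof}
We use the eigenfunctions of $A_0$ and the coordinates
$$z_n=2^{-1/2}\big(\omega_n^{1/2}(w,\varphi_n)+i\omega_n^{-1/2}(w_t,\varphi_n)\big),$$
so that $\|z\|$ is equivalent to $\A$. Let $\B_1$ and $\B_0$ be the Banach spaces of matrices defined respectively by
$$|S_{nj}|\lesssim\frac{\sqrt{nj}}{(1+|n-j|)^2},\qquad\qquad|S_{nj}|\lesssim\frac{\sqrt{nj}}{(n+j)(1+|n-j|)^2}.$$
Both $\B_0\B_1$ and $\B_1\B_0$ are contained in $\B_1$. Let $\ell^2_s$ be $\ell^2$ with the weight $n^s$. By Schur's test, $\B_0$ acts boundedly on $\ell^2_s$ for $|s|\le\frac12$, and $\B_1$ maps $\ell^2_{1/2}$ to $\ell^2_{-1/2}$.

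\step1 We claim that $A_0^{-1/4}\mathcal DA_0^{-1/4}\in\B_1$ for every symmetric second-order operator $\mathcal D$, with a norm controlled by finitely many derivatives of its coefficients.

Let $n<j$. Let $\mathcal E$ be the class of functions $\beta_0\varphi_n+n^{-1}\beta_1\varphi_n'$, with $\beta_0,\beta_1$ smooth uniformly in $n$. By the equation for $\varphi_n$, the operator $A_0-\omega_n^2$ maps $\mathcal E$ to $n\mathcal E$. Green's formula gives
$$(\omega_j^2-\omega_n^2)(e,\varphi_j)=((A_0-\omega_n^2)e,\varphi_j)+O\big(j\max_{\p I}|e|\big).$$
Since $\omega_j^2-\omega_n^2\gtrsim j(j-n)$, we first get $(e,\varphi_j)=O(1/(j-n))$ for $e\in\mathcal E$. Now $e=n^{-2}\mathcal D\varphi_n$ belongs to $\mathcal E$ and is $O(1/n)$ on $\p I$. A second use of the formula gives $|(\mathcal D\varphi_n,\varphi_j)|\lesssim nj(j-n)^{-2}$. The diagonal entries are $O(n^2)$, and the claim follows.

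\step2 Write (\ref{lin}) as an equation for $i\dot z$. On its right side, add and subtract $\frac k2\p|\alpha|^2/\p\bar z$, and regard the subtracted term as a source. The coefficients of the linear form $\alpha$ are $O(n^{-3/2})$, so the added matrices lie in $\B_1$. At $\e=0$ we have $|\alpha|^2=2|z_m|^2$. Therefore
\begin{equation}\label{zeq}
i\dot z=Hz+B\bar z+\tilde h,\qquad\|\tilde h\|\le C|\alpha|+\|A_0^{-1/4}h\| ,
\end{equation}
where $H=H^*$ and $B=B^T$ are smooth graded functions with values in $\B_1$. At $\e=0$, $B$ vanishes and $H$ is diagonal, with entries $\tilde\omega_n=\omega_n$ for $n\ne m$ and $\tilde\omega_m=k+1$.

\step3 Let $\mathcal P$ be the projection on the harmonics $|l|\le k$ in $\theta$. We look for a symmetric matrix $S\in C^1(\R/2\pi\mathbb Z;\B_0)$ such that
\begin{equation}\label{mric}
HS+S\bar H-S\bar BS-B=i\omega\p_\theta\mathcal PS .
\end{equation}
At $\e=0$, $S=0$, the linearization multiplies the $l$-th harmonic of $S_{nj}$ by $\tilde\omega_n+\tilde\omega_j+l$ if $|l|\le k$, and by $\tilde\omega_n+\tilde\omega_j$ otherwise. By (H2), these numbers are at least a constant times $n+j$ in absolute value. Only finitely many harmonics are exceptional, so the linearization is an isomorphism from the symmetric elements of $C^1(\B_0)$ onto those of $C^1(\B_1)$.

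The implicit function theorem gives a solution $S=O(\e)$ which is smooth in $\e$. By induction, its Taylor coefficient of order $j\le k$ has degree at most $j$ in $\theta$. Thus $\mathcal R=i\omega\p_\theta(1-\mathcal P)S$ is $O(\e^{k+1})$ in $\B_0$, and hence as an operator on $\ell^2$.

\step4 Set $\mathcal H=H-S\bar B$, $y=z+S\bar z$ and $\mathcal Q=1-S\bar S$, noting that $\bar S=S^*$. From (\ref{zeq}) and (\ref{mric}),
$$i\dot S=\mathcal HS+S\bar H-B+\mathcal R,\qquad i\dot y=\mathcal Hy+\mathcal R\bar z+\tilde h-S\bar{\tilde h}.$$
The first identity and its adjoint give
$$\dot{\mathcal Q}+i\mathcal H\mathcal Q-i\mathcal Q\mathcal H^*=i\mathcal R\bar S-iS\mathcal R^* .$$
We take $\tilde\A^2=(\mathcal Q^{-1}y,y)$. In its time derivative the terms containing $\mathcal H$ cancel, and the others are bounded by a fixed constant times $\|\mathcal R\|\|z\|^2+\|\tilde h\|\|z\|$. All pairings are legitimate, since $z\in\ell^2_{1/2}$ and $\mathcal Q^{-1}$ is bounded on $\ell^2_{\pm1/2}$.
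\end{proof}

\section{Breakdown for (\ref{eq})}\label{s8}
\begin{proof}[Proof of Theorem \ref{oned}]
Let $n_0$ be a constant independent of $N$ and $K$, to be fixed in Step 4. Put
$$\Lambda=\e^{-n_0},\qquad\delta=\e\Lambda^{-N},\qquad T_1=2|\log\delta|/\Gamma,$$
and choose $K>k$ such that $\e^K\le\delta/\Lambda$. Observe that $\e\gamma T_1\to0$ as $\e\to0$, so that $T_1\le\e^{-k-1}$.

\step1 {\it The data.} Apply (L2) to $\psi^a$ on $[-1,0]$, with the residual switched off near $t=0$. This gives data at $t=0$ which are compatible to all orders and within $O(\e^{K+1})$ of those of $\psi^a$ in every $C^j$. To the velocity we add the pulse
$$\delta\Lambda^{-1}\chi(\Lambda(x-x_0)),\qquad\chi\in C_c^\infty(\R),\quad\chi'(0)=1 .$$
The data remain compatible and are $O(\e)$ in $C^{N+1}$. Let $\psi$ be the solution, and define
$$w=\psi-\psi^a,\qquad Y_\pm=P_\pm(Z_\pm-Z_\pm^a),\qquad\M(t)=\max_{x,\pm}|Y_\pm| .$$
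Initially $\A\lesssim\delta/\Lambda$, $\M\lesssim\delta$, and $Y_+(0,x_0)\gtrsim\delta$.

Fix $M_0$ so large that $Y_\pm=M_0$ implies $Z_\pm>Z_0$. Let $T\le T_1$ be maximal such that, on $[0,T)$, the solution is smooth and
\begin{equation}\label{boot}
\M<M_0,\qquad\A<\e^{2k+2}\delta,\qquad|U-U^a|<\e .
\end{equation}
By (L1), the solution is smooth up to $T$.

\step2 {\it The equation along rays.} The definition of $Z_\pm$ and the equation (\ref{eq}) give $M\lesssim\M+\sup|U-U^a|+\e^K$. By Lemma \ref{interp} and Young's inequality,
\begin{equation}\label{MM}
M\le C_1(\M+\A)+C\e^K,\qquad|U-U^a|\lesssim\e^{k+1}(\M+\delta).
\end{equation}
The identities (\ref{R1}) and (\ref{R2}) hold for $\psi^a$ up to $O(\e^K)$. We subtract, and apply Lemma \ref{phase}. Along every ray of $\psi$, the functions $\Xi$ and $Y$ are continuous and satisfy
\begin{align}
\dot\Xi&=-\gamma\sin k\Xi+O(\e\gamma),\label{xi}\\
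\dot Y&=\tilde\kappa Y^2+\Gamma\cos(k\Xi)\,Y+O\big(\e\gamma(\M+\delta)\big),\label{Y}
\end{align}
where $0<\kappa_0\le\tilde\kappa=\kappa/P\le\kappa_1$. On the $D_+$ ray which starts at $(0,x_0)$, equation (\ref{xi}) keeps $\Xi=O(\e)$. Let $Y_*$ be the value of $Y$ on this ray.

\step3 {\it Growth of the slope.} All assertions in this step are restricted to $t\le T$. By (\ref{Y}), the Lipschitz function $\M_*=e^{-\Gamma t}(\M+\delta)$ satisfies
$$\dot\M_*\le(\kappa_1e^{\Gamma t}\M_*+C\e\gamma)\M_* .$$
Define $T_0\le T_1/2$ by $\delta e^{\Gamma T_0}=\beta\gamma$, where $\beta>0$ is a small fixed number. Then $\M_*\lesssim\delta$ on $[0,T_0]$. On this interval we also have $\frac d{dt}(e^{-\Gamma t}Y_*)\ge-C\e\gamma\delta$. Since $\e\gamma T_1\to0$, it follows that
$$\int_0^{T_0}\M\lesssim1,\qquad\sup_{[0,T_0]}\M\lesssim\gamma,\qquad Y_*(T_0)\gtrsim\gamma .$$

Choose a constant $\beta'$ so large that $\M<\beta'\gamma$ on $[0,T_0]$, and that (\ref{Y}) gives
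\begin{equation}\label{dom}
\dot Y\ge\tfrac12\kappa_0Y^2\qquad\text{wherever }|Y|=\M\ge\beta'\gamma .
\end{equation}
As long as $\M\le\beta'\gamma$, we have $\dot Y_*\ge\frac12\Gamma Y_*$ for $t\ge T_0$. Hence $\M$ reaches $\beta'\gamma$ within a further time $O(1/\gamma)$, during which $\int\M\lesssim1$.

By (\ref{dom}), a running maximum of $\M$ at or above the level $\beta'\gamma$ cannot be attained at a negative value of $Y$, for $|Y|$ would have been larger just before. From then on, therefore, $\M=\max Y$ and $\dot\M\ge\frac12\kappa_0\M^2$. This last stage takes a time $O(1/\gamma)$ and contributes at most $2\kappa_0^{-1}\log(M_0/\beta'\gamma)$ to $\int\M$. We conclude that
\begin{equation}\label{int}
T\le T_0+O(1/\gamma)<T_1,\qquad\int_0^TM\,dt\le C_2|\log\e| ,
\end{equation}
and that $\M(T)=M_0$ is possible only if $\max Y(T)=M_0$.

\step4 {\it The action stays small.} The function $w$ solves (\ref{lin}) with
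$$h=\p_x[\mathcal N_1]+\mathcal N_0+O(\e^{K+1}),$$
where $\mathcal N_0$ and $\mathcal N_1$ are as in Lemma \ref{interp}, with bounds independent of $K$ for small $\e$. After an integration by parts, the integrals in (\ref{al}) are $O(\|w\|_{H^1}^2+\e^K)$. By Lemma \ref{interp} this is $O(\delta^{4/3}+\e^K)$, and so $O(\delta/\Lambda)$ because $N\ge3$. Integrating (\ref{al}) gives $|\alpha|\lesssim T_1^2\delta/\Lambda$. Lemma \ref{action} and (\ref{bil}) now yield
$$\frac d{dt}\tilde\A\le(C\e^{k+1}+C_3M)\tilde\A+CT_1^2\delta/\Lambda .$$
By (\ref{int}), $\A\lesssim\e^{-C_2C_3-3k-3}\,\delta/\Lambda$. We fix $n_0=C_2C_3+5k+6$, and obtain $\A\lesssim\e^{2k+3}\delta$.

Together with (\ref{MM}), this shows that the last two inequalities of (\ref{boot}) remain strict at $T$. Since $T<T_1$, we must have $\max Y(T)=M_0$. Lemma \ref{crit} applies at $t_0=T$.
\end{proof}

\section{The resonant shells}\label{s9}
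We return to (\ref{rad}), with $\lambda+2\mu=1$, $a=a_m$ and $b=b_m$. At $\sigma=0$ we take $\bar r=0$. In this section all asymptotic notation refers to $m\to\infty$.

\subsection{The spectrum}
The equation $-\psi''+2x^{-2}\psi=\omega^2\psi$ has the solution $e^{i\omega x}(1+i/\omega x)$. The eigenfrequencies are therefore given by
\begin{equation}\label{spec}
\omega_n\ell=n\pi+\vartheta(\omega_n),\qquad\vartheta(\omega)=\arctan\omega b-\arctan\omega a=\arctan\frac{\omega\ell}{1+ab\omega^2}.
\end{equation}
Here $0<\vartheta<\pi/2$, and $\omega\ell-\vartheta(\omega)$ increases from $0$. By (\ref{shell}), $\vartheta(1)=\pi/3$. Hence $\omega_m=1$, $\rho(0)=m+\frac13$ and $k=3$.

We check (H2). If $\omega_n=l\ge2$, then $\vartheta(l)\equiv l\pi/3\pmod\pi$, and so $\vartheta(l)=\pi/3$. This is impossible, because $ab>1$ makes $\vartheta$ strictly decreasing on $[1,\infty)$.

If two eigenfrequencies satisfy $\omega+\omega'=l$, then $\vartheta(\omega)+\vartheta(\omega')\equiv l\pi/3\pmod\pi$. This excludes $l=3$. It also excludes $l=1$: for $\pi/\ell\le\omega\le1$ we have $1+ab\omega^2\le\omega\ell(1/\pi+1/\sqrt3)<\omega\ell$, and so $\vartheta(\omega)>\pi/4$.

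For $l=2$, put $\varpi=\omega\omega'$. The number $(1-b^2\varpi+2ib)(1-a^2\varpi-2ia)$ must have argument $2\pi/3$. By (\ref{shell}) this implies
$$2(1+ab)(1+ab\varpi)+(1-a^2\varpi)(1-b^2\varpi)+4ab=0 .$$
The roots are $1$ and $3(1+2ab)/(ab)^2$. The first gives $\omega=\omega'=\omega_m$. For the second, the smaller frequency satisfies $\omega\ell\to3\sqrt3\in(3\pi/2,2\pi)$, which contradicts (\ref{spec}). Thus (H2) holds for large $m$.

\subsection{The resonance coefficient}
\begin{lemma}\label{coef}
If $g=\Phi_{ppp}(0)\ne0$, then $\cc\ne0$ for all large $m$.
\end{lemma}

\begin{proof}
Let $\sum_l\zeta^l\hat\psi_l(x)$ be the top part of $\psi^a$. Only $l\le3$ matters. Replacing $\zeta$ by a nonzero complex multiple multiplies $\cc$ by a nonzero factor, so we may normalize $\hat\psi_1$ as we wish. We have
$$-\hat\psi_l''+2x^{-2}\hat\psi_l-l^2\hat\psi_l=\mathcal N_l ,$$
where $\mathcal N_l$ is the coefficient of $\zeta^l$ in the nonlinear terms of (\ref{eq}). These consist of $gx^{-1}\psi_x\psi_{xx}$ and of monomials in $\psi,\psi_x,\psi_{xx}$, of degree at least two, whose coefficients are $O(x^{-2})$.

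\step1 Let $e_l=e^{ilx}(1+i/lx)$. By variation of constants,
$$il\hat\psi_l=Q_l^-e_l-Q_l^+\bar e_l,\qquad(Q_l^+)'=-\tfrac12\mathcal N_le_l,\qquad(Q_l^-)'=-\tfrac12\mathcal N_l\bar e_l ,$$
and $\hat\psi_l'=Q_l^+e^{-ilx}+Q_l^-e^{ilx}+O(|Q_l^\pm|/x)$. Put $\L=2\log(b/a)$, which tends to infinity, and define on the unfolded interval
$$V_l(s)=-\tfrac i2g\L\,Q_l^+e^{-ila}\quad(s<\ell),\qquad V_l(s)=-\tfrac i2g\L\,Q_l^-e^{il(2b-a)}\quad(s>\ell).$$
The boundary condition at $b$ makes $V_l$ continuous at $s=\ell$, up to a factor $1+O(1/b)$. With $\jj=e^{2i\ell}=e^{2\pi i/3}$, the condition at $a$ is
\begin{equation}\label{bc}
V_l(2\ell)=\mu_lV_l(0),\qquad\mu_l=\jj^l\,\frac{la-i}{la+i}.
\end{equation}
As $a\to1/\sqrt3$, we have $\mu_2\to(-13+3\sqrt3i)/14$ and $\mu_3\to e^{-i\pi/3}$. Neither limit is $1$.

We normalize $V_1(0)=1$. By induction on $l\le3$, we claim that $V_l=O(1)$ and
\begin{equation}\label{V}
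\frac{dV_l}{ds}=\frac1{x\L}\Big[-\frac l2\sum_{j+j'=l}V_jV_{j'}+\text{oscillating terms}+O(1/x)\Big].
\end{equation}
Each oscillating term is a bounded constant times $e^{inx}$, with $n$ a nonzero integer, times two amplitudes $V_j,V_{j'}$ of lower index, evaluated on either half of the round trip. Indeed, (\ref{V}) follows by inserting the expression for $\hat\psi_j'$, and its analogue for $\hat\psi_j''$, into $\mathcal N_l$. It bounds the variation of $V_l$, because $\int_0^{2\ell}ds/x=\L$. Then (\ref{bc}) bounds $V_l(0)$.

In particular $dV_l/ds=O(1/x\L)$. An integration by parts shows that the oscillating terms contribute $O(1/\L)$ to the integral of (\ref{V}), and so does the remainder. In the variable $\tau=\L^{-1}\int_0^sds/x\in[0,1]$, the $V_l$ therefore converge uniformly. The limit $V(\tau,\zeta)=\sum V_l(\tau)\zeta^l$ solves, modulo $\zeta^4$, the Burgers equation
\begin{equation}\label{burg}
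V_\tau+V\,\zeta V_\zeta=0,\qquad V(0,\zeta)=\zeta+v_2\zeta^2+v_3\zeta^3 .
\end{equation}
Integrating it gives $V_2(1)=v_2-1$ and $V_3(1)=v_3-3v_2+\frac32$. By (\ref{bc}),
$$v_2=\frac12+\frac{\sqrt3}{18}i,\qquad v_3=\frac14+\frac{\sqrt3}{12}i .$$

\step2 We have $1/c=1-g\psi_x/2x$, up to terms in $(\psi,\psi_x)$ with coefficients $O(x^{-2})$. Along a ray, put $\zeta(s)=\e e^{i(\theta-s)}$. The top part of the ray equation is
$$\frac{d\log\zeta}{ds}=\frac1{x\L}\sum_l\big[V_l+\text{oscillating terms}+O(1/x)\big]\zeta^l ,$$
where the oscillating terms now come from the wave travelling in the opposite direction. The first Taylor coefficients of $\zeta(s)$ with respect to $\zeta(0)$ solve a triangular system, to which the argument of Step 1 applies. They converge to those of the flow $d\log\zeta/d\tau=V$. By (\ref{burg}), $V$ is constant along this flow. Hence the top part of $\Pi$ converges, modulo $\zeta^5$, to
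$$\zeta\mapsto\jj\,\zeta\exp(\zeta+v_2\zeta^2+v_3\zeta^3).$$

\step3 Conjugate this map by $\zeta\mapsto\zeta\exp(h_1\zeta+h_2\zeta^2)$. The terms of order one and two in the exponent disappear when
$$h_1=\frac1{1-\jj}=\frac12+\frac{\sqrt3}6i,\qquad h_2=\frac{v_2+\jj h_1}{1-\jj^2}=\frac19+\frac{\sqrt3}9i .$$
The coefficient of order three, which is the limit of $i\cc$, equals
\begin{align*}
v_3+\jj h_1\big(v_2+\tfrac12\big)+2\jj^2h_2
&=\Big(\frac14+\frac{\sqrt3}{12}i\Big)+\Big(-\frac{19}{36}+\frac{5\sqrt3}{36}i\Big)+\Big(\frac29-\frac{2\sqrt3}9i\Big)\\
&=-\frac1{18}.\qedhere
\end{align*}
\end{proof}

\subsection{Proof of Theorem \ref{main}}
The function $r_0=x^{-2}-x/a^3$ solves the linear static equation and vanishes at $a$. Let $\bar r=\sigma r_0+O(\sigma^2)$ be the static solution with the boundary values of $\sigma r_0$. It remains to prove that $\rho'(0)\ne0$.

Put $\tr=p+2\beta$ and $\dv=p-\beta$. By isotropy, the cubic part of $\Phi$ is $c_1\tr^3+c_2\tr\dv^2+c_3\dv^3$. By (\ref{nd}b),
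$$g_*:=4c_2+6c_3=\tfrac13(2\Phi_{ppp}-\Phi_{pp\beta})(0)\ne0 .$$
The term $-x/a^3$ of $r_0$ is a uniform dilation. It multiplies the linearized operator by a constant, and does not change $\rho$. We discard its contributions to $\omega_m'$ and $L'$. The term $x^{-2}$ has $\tr=0$ and $\dv=-3x^{-3}$. Let $y$ be the $m$-th eigenfunction in the variable $r$, and let $\tr,\dv$ now denote its strains. First-order perturbation theory gives
$$2\omega_m'\int_Ix^2y^2=-3\int_I\big(4c_2\tr\dv+6c_3\dv^2\big)\frac{dx}x,\qquad L'=\frac{3g_*}2\int_I\frac{dx}{x^3}.$$
We may take $\tr=x^{-1}\sin(x-\text{const})$ and $y=-\tr'$. Then $\int x^2y^2=\ell/2+O(1)$, and $\tr^2=1/(1+x^2)$ on $\p I$. We also have
$$\dv/x=(y/x)',\qquad\dv=\tr-3y/x,\qquad(\tr^2+y^2)'=-4y^2/x .$$
Integration by parts now yields
$$\int_I\frac{\dv^2}x=\int_I\frac{\tr\dv}x=\int_I\frac{y^2}x=\frac14\Big(\frac1{1+a^2}-\frac1{1+b^2}\Big).$$
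Since $a^2\to1/3$,
$$\pi\rho'(0)=\ell\omega_m'+L'\longrightarrow-\frac9{16}g_*+\frac94g_*=\frac{27}{16}g_*\ne0 .$$
Thus (H1)--(H3) hold for large $m$. Theorem \ref{oned} and Lemma \ref{crit} give the result. \qed

\subsection{Proof of Theorem \ref{rest}}
Take $\bar r=0$ and $a=a_m+\sigma$, and return to a fixed interval by an affine change of $x$. At $\sigma=0$ the equation is the one just studied. By (\ref{spec}), $\omega_m'(0)=O(1/\ell)$ and
$$\pi\rho'(0)=-(1+a_m^2)^{-1}+O(1/\ell)\ne0 .$$
Theorem \ref{oned}, with $N+4$ in place of $N$, gives a breaking wave. By (L1) it extends to $[-1,0]$, where it is $O(\e)$ in $C^{N+2}$. Multiply $r$ by a cutoff in time which vanishes near $t=-1$ and equals $1$ for $t\ge-\frac12$. Let $f$ be the resulting residual, and translate time by $1$. \qed

\section{Uniqueness for (\ref{fsi})}\label{s10}
\begin{proof}[Proof of Theorem \ref{unique}]
Let $\bar\eta$ be the pressure wave, with pressures $\bar q_i(t)$ on the two faces $\Gamma_i$ of the shell. Let $(\eta,u,q)$ be a classical solution with the same data, and put $w=\eta-\bar\eta$. By a continuity argument, it suffices to show that $w=0$ and $u=0$ on a short interval, on which $\|w\|_{C^1}$ is small. Set
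$$\mathcal E=\frac12\int_{\Omega^f(t)}|u|^2+\int_{\os}\Big(\frac12|w_t|^2+W(\nabla\eta)-W(\nabla\bar\eta)-DW(\nabla\bar\eta):\nabla w\Big).$$
If $\delta_*$ is small, Korn's inequality gives $\|u\|_{L^2}^2+\|w_t\|^2_{L^2}+\|w\|_{H^1}^2\lesssim\mathcal E+\|w\|_{L^2}^2$.

We test the fluid equation with $u$ and the difference of the solid equations with $w_t$. Since $\bar\eta_t=0$ on $\p\os$, the terms containing the traction of $\eta$ cancel, and
$$\dot{\mathcal E}\le C\|w\|_{H^1}^2+\sum_i\bar q_i\,\dot l_i,\qquad l_i=\int_{\Gamma_i}\operatorname{Cof}(\nabla\bar\eta)\mathbf n\cdot w .$$
Here we used that $\operatorname{Cof}(\nabla\bar\eta)\mathbf n$ does not depend on time.

By incompressibility, $\eta(t,\Gamma_i)$ and $\bar\eta(t,\Gamma_i)$ enclose the same volume. Let $\chi_i$ be a cutoff equal to $1$ near $\Gamma_i$ and to $0$ near the other face. Then
$$\int_{\os}\det\nabla(\bar\eta+\chi_iw)=\int_{\os}\det\nabla\bar\eta .$$
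The linear term in the expansion of the left side is $l_i$. Hence $|l_i|\lesssim\|w\|^2_{H^1}$, with a constant depending only on $a$ and $b$. Integrating by parts in time, we find
$$\mathcal E(t)\le\sum_i\bar q_i(t)l_i(t)+C\int_0^t\|w\|_{H^1}^2 .$$
Since $\bar q_i=O(\delta_*)$, the first term can be absorbed. Gronwall's inequality gives $w=0$ and $u=0$. The pressure is then determined by the interface condition.
\end{proof}

\section{The case of an arbitrary shell}\label{s11}
\begin{proof}[Proof of Theorem \ref{generic}]
Let $\mathcal G_N\subset\mathcal W$ be the set of materials which have a breaking pressure wave with $[\eta]_N<1/N$. It suffices to show that the interior of $\mathcal G_N$ is dense. We start from any $W$ satisfying (\ref{nd}a), which is a dense condition.

\step1 {\it Perturbations of the material.} Fix a static solution $\bar r$ with $\bar r(a)=0$ and with $\bar r(b)\ne0$ very small. By the scaling invariance, $r_*=x\bar r'-\bar r$ solves the linearized static equation. After division by a constant, $r_*$ is close to $x^{-2}$ in $C^\infty$, so it does not vanish. The strains $(\bar r',\bar r/x)$ thus describe a graph $p=\bar p(\beta)$ which avoids the diagonal $p=\beta$, and along which $x$ is a function of $\beta$.

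Fix a compact interval $I'$ in the interior of $I$. For $j\ge2$ and $\phi\in C^\infty$ supported in $I'$, add to $\Phi$ the function
\begin{equation}\label{pert}
\phi(x(\beta))\,(p-\bar p(\beta))^j,
\end{equation}
cut off outside a small neighborhood of the graph. This is induced by a perturbation of $W$: take $1+p$ to be one principal stretch and $1+\beta$ the mean of the other two, cut off in the difference of those two, and symmetrize. The perturbation tends to zero with $\phi$, and $\bar r$ remains a static solution.

The vector $(r_*',r_*/x)$ is tangent to the graph. Therefore, for an increment $y$ of $r$, the linear part of $p-\bar p(\beta)$ is $\mathsf n[y]=r_*(y/r_*)'$.

\step2 {\it The spectrum.} Take $j=2$, which changes $c^2$ by $2\phi$. Put $k_0=x^2r_*^2$ and $k_1=c^2k_0$. By Jacobi's factorization, the second variation of the energy is $\int k_1((y/r_*)')^2$. For the $n$-th eigenfunction $y_n$, the function $f_n=k_1(y_n/r_*)'$ satisfies $-(f_n'/k_0)'=\omega_n^2f_n/k_1$.

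Let $ds=dx/c$ and $Y_n=(k_0k_1)^{-1/4}f_n$, normalized by $\int Y_n^2\,ds=1$. A variation $\delta c$ of the speed produces
\begin{equation}\label{var}
\delta\log(\omega_nL)=\int\frac{\delta c}c\Big(Y_n^2-\frac1L\Big)ds .
\end{equation}
Moreover $-\p_s^2Y_n+\mathsf qY_n=\omega_n^2Y_n$, where $\mathsf q=(k_0k_1)^{1/4}\p_s^2(k_0k_1)^{-1/4}$. As $\bar r(b)$ and $\phi$ tend to zero, $(k_0k_1)^{-1/4}$ becomes proportional to $x$, and so $\mathsf q\to0$.

Hence $Y_n$ is close to a sinusoid of frequency $\omega_n$, uniformly in $n$. The $\omega_n$ are uniformly separated from each other and from $0$. A bounded number of exponentials with uniformly separated frequencies has a uniformly positive Gram matrix on a given interval. Thus, for small $\bar r(b)$ and $\phi$, the functions $1,Y_1^2,Y_n^2,Y_{n'}^2$ are linearly independent on $I'$ for all $1<n<n'$.

By (\ref{var}), each map $\phi\mapsto(\omega_1L,\omega_nL,\omega_{n'}L)$ is a submersion. We take $m=1$, for which $\rho>1$ by (\ref{spec}). There are arbitrarily small $\phi$ for which $\rho$ is rational with denominator $k\ge3$. On the corresponding level set of $\rho$, each of the countably many relations excluded by (H2) defines a closed set with empty interior. By Baire's theorem we can arrange (H2).

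\step3 {\it The resonance coefficient.} Now add a term (\ref{pert}) with $j=k+2$. It changes neither the spectrum nor $\psi^a$ up to order $\e^k$. It changes the top part of $1/c^a$, at order $k$, by a nonzero multiple of $\phi\,c^{-3}\mathsf n[y_1]^k\zeta^k$. Since $e^{2ik\omega_1L}=1$, the coefficient $\cc$ changes by a nonzero multiple of
$$\int_I\phi\,c^{-3}\,\mathsf n[y_1]^k\cos(k\omega_1s)\,dx,\qquad s=\int_a^x\frac{dx}c .$$
The factor multiplying $\phi$ does not vanish identically on $I'$. So an arbitrarily small $\phi$ gives (H3).

\step4 {\it Conclusion.} Let the parameter $\sigma$ multiply a further term (\ref{pert}) with $j=2$, chosen by (\ref{var}) so that $\rho'(0)\ne0$. Theorem \ref{oned} gives a material $W'$, as close to $W$ as we wish, and a pressure wave with $[\eta]_N<1/2N$ which satisfies the strict inequalities of Lemma \ref{crit} at a time $t_0$.

For $W''$ close to $W'$, the static solution is close to $\bar r$, and the same $\psi$ solves the new equation on $[0,t_0]$ up to a small residual. Switch this residual off on a short interval $[0,\tau]$. By (L2), we obtain a solution for $W''$ on $[\tau,t_0]$ which is as close to $\psi$ as we wish in $C^{N+2}$. It still satisfies the hypotheses of Lemma \ref{crit} at $t_0$. If $\e$ was taken small enough, then with $\tau$ as the initial time this solution has $[\eta]_N<1/N$. Hence $W'$ is an interior point of $\mathcal G_N$.
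\end{proof}

\end{document}
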